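# Caps in dimension at least seven have size $o(q^{n-1})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cap is a set of points with no three collinear. A cap in $\mathrm{PG}(n,q)$ trivially has $O(q^{n-1})$ points, and conics and ovoids attain this order for $n=2,3$. We prove that for every $n\ge7$ a cap has $o(q^{n-1})$ points as $q\to\infty$ through all prime powers. Thus the averaging bound for line-evasive sets cannot be attained with two points per line. It also follows that $\mathbb F_q^n$ contains only $2^{o(q^{n-1})}$ caps.

## 1. Introduction

A subset of $\mathbb F_q^n$ is *$(k,r)$-evasive* if it meets every $k$-flat in fewer than $r$ points. Such a set has $O(q^{n-k})$ points. Following Sudakov and Tomon [13], Lim, Nie and Zeng [7] ask for the least $r$ for which this order is attained as $q\to\infty$. They show that $r=O_k(n^{1+1/2+\dots+1/k})$ suffices, and that there are at most $2^{O(q^{n-k})}$ evasive sets. For lines, however, even the smallest possible answer $r=3$ had not been excluded in any dimension.

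This case is the classical cap problem, which goes back to Bose [2]. Let $m_2(n,q)$ be the largest size of a cap in $\mathrm{PG}(n,q)$. The following is known for fixed $n$ and large $q$.

* Projection from a point of the cap gives $m_2(n,q)=O(q^{n-1})$. This is sharp for $n=2,3$.
* The best constructions have order $q^{\lfloor 2n/3\rfloor}$ and go back to Segre [11].
* For $n\ge4$, geometric upper bounds such as those of Nagy–Szőnyi [8] and Thas [15] improve the constant or the lower-order terms, but remain of order $q^{n-1}$. See the survey [4].
* The Ellenberg–Gijswijt theorem [3] gives a power saving in fixed odd characteristic $p$ when $n$ exceeds a constant multiple of $\log p$. It gives no improvement for fixed $n$ and large prime $q$.
* Ihringer [5] obtains stronger bounds under regularity hypotheses on the secants.

Ihringer and Verstraëte [6, Conjecture 6.1] conjecture a bound $O(q^{n-1-\varepsilon})$ in higher dimensions. To my knowledge, even $m_2(n,q)=o(q^{n-1})$ was not known for any fixed $n$. We prove this for all $n\geq 7$.

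**Theorem 1.** *For every $\delta>0$ there is $q_0$ such that*
$$m_2(n,q)\le\delta q^{n-1}$$
*for all prime powers $q\ge q_0$ and all $n\ge7$.*

**Corollary 2.** *Fix $n\ge7$ and let $q\to\infty$.*

1. *If $\mathbb F_q^n$ has $(1,r)$-evasive sets of size $\Omega(q^{n-1})$ for infinitely many $q$, then $r\ge4$.*
2. *The number of caps in $\mathbb F_q^n$ is $2^{o(q^{n-1})}$.*
3. *A linear code over $\mathbb F_q$ with redundancy $n+1$ and minimum distance at least $4$ has length $o(q^{n-1})$.*

*Proof.* Part 1 is immediate. For part 2, the container construction of [7, Section 5], with $(k,r)=(1,3)$, gives $2^{o(q^{n-1})}$ sets of size $O(q^{n-1})$ such that every cap lies in one of them. Each has $2^{o(q^{n-1})}$ subsets of size at most $m_2(n,q)$. For part 3, the columns of a parity-check matrix form a cap. ∎

We do not obtain the conjectured power saving or an explicit rate of decay. The dimensions $4,5,6$ remain open.

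**Outline.** A cap of size $\delta q^{n-1}$ has about $q^3$ large Fourier coefficients. Their additive statistics are those of the "additively nonsmoothing" spectra that Bateman and Katz [1] studied for caps over $\mathbb F_3$. Their structure theorem loses too much to be applied here, so we use two other ideas.

First, a modulated count of collinear triples shows that a natural graph on the spectrum has no sparse cut (Section 3). This forces a positive proportion of the spectrum onto $q^{2+o(1)}$ parallel lines (Section 4), which singles out an affine chart (Section 5). Second, a count of rearranged walks removes the $q^{o(1)}$ losses (Section 6). The result is a large subset of the cap with *bounded* doubling, and the triangle removal lemma finds three collinear points in it (Section 7).

**Standard tools.** For finite subsets of an abelian group, put $\mathsf E(X,Y)=\sum_s|X\cap(Y+s)|^2$ and $\mathsf E(X)=\mathsf E(X,X)$. Then $\mathsf E(X,Y)^2\le \mathsf E(X)\mathsf E(Y)$. We use the following results; see [14].

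* **Balog–Szemerédi–Gowers.** If $K\ge2$ and $\mathsf E(X)\ge|X|^3/K$, then some $X'\subseteq X$ has $|X'|\ge K^{-O(1)}|X|$ and $|X'-X'|\le K^{O(1)}|X'|$.
* **Ruzsa's triangle inequality.** $|X-Y||Z|\le|X-Z||Z-Y|$.
* **Plünnecke–Ruzsa.** If $|X-X|\le K|X|$, then $|kX-lX|\le K^{k+l}|X|$.
* **Freiman–Ruzsa.** In a vector space over $\mathbb F_2$, if $|X+X|\le K|X|$, then $X$ lies in a coset of a subgroup of size $O_K(|X|)$.
* **Ruzsa–Szemerédi [9].** For each $c>0$ and all large $v$, a graph on $v$ vertices that is a union of at least $cv^2$ edge-disjoint triangles contains a further triangle.

## 2. The spectrum of a large cap

Averaging over $7$-dimensional projective subspaces gives $m_2(n,q)\le2q^{n-7}m_2(7,q)$ for $n\ge7$. It therefore suffices to treat $n=7$.

Suppose for a contradiction that, for some $\delta>0$ and a sequence $q\to\infty$, there are caps $\mathcal K\subset\mathrm{PG}(7,q)$ with $|\mathcal K|\ge\delta q^6$. We pass to subsequences freely.

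The symbols $\ll,\gg,\asymp,O(\cdot)$ hide constants depending only on $\delta$. We write $x\lessapprox y$ for $x\le q^{o(1)}y$. The $o(1)$ may depend on fixed parameters, but it is uniform over the points and sets being quantified.

Let $V=\mathbb F_q^8$ and fix a nontrivial additive character $e$ of $\mathbb F_q$. Put
$$\hat f(\xi)=\mathbb E_x f(x)e(-\xi\cdot x),\qquad \check v(x)=\sum_\xi v(\xi)e(\xi\cdot x).$$
Norms, inner products and convolutions use averages on the physical side and sums on the frequency side. A set or function is *homogeneous* if it is invariant under multiplication by $\mathbb F_q^*$.

Let $A\subset V$ be the set of nonzero vectors representing points of $\mathcal K$. Its density is $\alpha\asymp1/q$. Define
$$\mu=1_A/\alpha,\qquad b=\widehat{\mu-1},\qquad w=b^2,\qquad F=\check w=\mu*\mu-1.$$
These functions are real and homogeneous. Let $w_j$ be the $j$-fold convolution of $w$, and write $w(S)=\sum_{\xi\in S}w(\xi)$.

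**Lemma 3.** *We have*
$$\|b\|_2^2\ll q,\qquad \|b\|_1\ll q^{9/2},\qquad \|b\|_\infty\ll q^{-1},\tag{1}$$
$$F(0)\ll q,\qquad |F(x)|\ll1\quad(x\ne0),\tag{2}$$
$$w(W)\ll1\quad\text{for every proper subspace }W\subset V,\tag{3}$$
$$\sum_\xi\hat\mu(\xi)\hat\mu(\xi-\zeta)\hat\mu(\xi-\eta)=O(q^{-5})\quad\text{for all }\zeta,\eta\in V.\tag{4}$$

*Proof.* Parseval gives $F(0)=\|b\|_2^2\le1/\alpha$, and Cauchy–Schwarz then bounds $\|b\|_1$. For $\xi\ne0$, homogeneity gives $1+(q-1)b(\xi)=\mathbb E_{x\in\xi^\perp}\mu(x)$. This is $O(1)$, because a hyperplane contains $O(q^5)$ points of $\mathcal K$. This proves (1).

Fix $x\ne0$ and count solutions of $x=y+z$ with $y,z\in A$. At most $q$ of them have $y$ parallel to $x$. In any other solution, $[z]$ is the unique second point of $\mathcal K$ on the line through $[x]$ and $[y]$. Thus $[y]$ determines $[z]$, and then $y$ and $z$. Hence $\mu*\mu(x)\le(|\mathcal K|+q)/(\alpha^2q^8)\ll1$, which proves (2).

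Estimate (3) follows from (2), since $w(W)=\mathbb E_{x\in W^\perp}F(x)$ and $|W^\perp|\ge q$.

The left side of (4) equals $\mathbb E_{y,z}\,\mu(-y-z)\mu(y)\mu(z)e(\zeta\cdot y+\eta\cdot z)$. Only parallel pairs $y,z$ contribute. So its modulus is at most $q|A|/(\alpha^3q^{16})\ll q^{-5}$. ∎

Separating the term $x=0$ in Fourier inversion and using (2) shows that, for $j=1,2$ and every $v$,
$$w_j*v=\big(\text{a constant of size }O(q^{j-8}\|v\|_1)\big)+v',\qquad\|v'\|_2\ll\|v\|_2.\tag{5}$$
Since $\|w\|_1\ll q$ and $\|w\|_2^2\ll q^{-1}$ by (1), we obtain
$$\|w_j\|_2^2\ll q^{-1}\quad(j=1,2,3),\qquad \|w*v\|_2\ll\|v\|_2\quad\text{if }|\operatorname{supp}v|\le q^6.\tag{6}$$

Taking $\zeta=\eta=0$ in (4) gives $\sum b^3=-1+o(1)$. For a small constant $c_0>0$, the terms with $-c_0/q<b<0$ contribute at least $-1/2$. Hence, by (1), the homogeneous set
$$B=\{\xi:b(\xi)\le-c_0/q\}$$
satisfies $|B|\asymp q^3$ and $1_B\ll q^2w$.

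## 3. The spectrum has no sparse cut

**Proposition 4.** *There are a constant $\beta>0$, a set $\Gamma$ with $1_\Gamma\lessapprox q^2w$, and a homogeneous set $B'\subseteq B\cap\Gamma$ with $|B'|\ge|B|/2$, such that the following holds. The symmetric matrix*
$$R(\zeta,\xi)=w_2(\zeta-\xi)\qquad(\zeta,\xi\in\Gamma)$$
*has all row sums $\lessapprox1$, and*
$$\langle1_X,R^21_Y\rangle\gtrapprox|X|\tag{7}$$
*whenever $X,Y\subseteq B'$, $|X|\ge q^{3-\beta}$ and $|Y|\ge|B'|/2$.*

*Proof.* Put $\omega=w*|b|$. By (1) and (5), $\omega$ is a constant $O(q^{-5/2})$ plus a function of squared $\ell^2$-norm $O(q)$. Therefore, for every nonempty $Z\subseteq V$,
$$\sum_Z|b|\,\omega^2\ll q^{-1/2}+q\max_Z|b|\ll1.\tag{8}$$

**Step 1: choosing scales.** Let $\varepsilon>0$ be a small constant, to be fixed in Step 4. Pass to a subsequence along which, for each integer $j\ge1$, the sum of $|b|\omega^2$ over $\{\omega\ge q^{1/j-1}\}$ converges. The limits are nondecreasing in $j$ and bounded. Choose $j_0$ whose limit is within $\varepsilon/2$ of their supremum, and put $\beta=1/(8j_0)$.

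Let $M=q^{1/j(q)}$, where $j(q)\to\infty$ sufficiently slowly. Then $M\to\infty$, $M=q^{o(1)}$, and for large $q$
$$\sum_{M/q\,\le\,\omega\,<\,q^{8\beta-1}}|b|\,\omega^2\le\varepsilon.\tag{9}$$
Define
$$\Xi=\{\omega\ge q^{8\beta-1}\},\qquad \Gamma=\{|b|\ge(Mq)^{-1},\ w_3\le M^2q^{-2}\},\qquad D=\{|b|\le M^3q\,w_2\}.$$
Then $1_\Gamma\le M^2q^2w$, so the row of $R$ indexed by $\zeta$ has sum at most $M^2q^2w_3(\zeta)\le M^4$. By (6),
$$|\{w_3>M^2q^{-2}\}|\ll q^3/M^4.\tag{10}$$
In particular, $|B\setminus\Gamma|=o(q^3)$.

**Step 2: a triple correlation is large.** Let $X,Y\subseteq B$ with $|X|\ge q^{3-\beta}$ and $|Y|\ge|B|/4$. Set
$$T=\mathbb E_{\zeta\in X,\,\eta\in Y}\sum_\xi b(\xi)b(\xi-\zeta)b(\xi-\eta).$$
Substituting $\hat\mu=1_{\{0\}}+b$ in (4) shows that the inner sum equals
$$-b(\zeta)b(\eta)-(b(\zeta)+b(\eta))\,b(\zeta-\eta)-b(\zeta)1_{\zeta=\eta}+O(q^{-5}).$$
By (1) and (6),
$$\mathbb E_{\zeta,\eta}|b(\zeta-\eta)|\le\frac{\|b\|_2\,\|1_B*1_B\|_2}{|X||Y|}\ll q^{-2+\beta}.$$
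So all terms but the first have average $o(q^{-2})$. As $b(\zeta)b(\eta)\ge c_0^2q^{-2}$, we get
$$|T|\ge\tfrac12c_0^2q^{-2}.\tag{11}$$

**Step 3: the frequencies in $\Xi$ contribute $o(q^{-2})$ to $T$.** Put $\nu=1_Y/|Y|$ and $f=q\check\nu$. Since $|\hat f|\ll w$, we have $\|f\|_4^4\ll\|w_2\|_2^2\ll1/q$. Hence $\mathbb E\,\mu|f|^4\ll1$.

Let $L=q^{2\beta}$ and write $\mu f=\psi+\psi'$, where $\psi=\mu f1_{|f|\le L}$. Then $\|\psi'\|_2^2\ll q/L^2$. As $|\psi|\le L\mu$,
$$\sum_\xi|\hat\psi(\xi)|^2\omega(\xi)\le L^2\,\mathbb E_z(\mu*\mu)(z)\,|\check\omega(z)|\ll L^2\big(\|w\|_2\|b\|_2+q^{-6}\|b\|_1\big)\ll L^2.$$
Here we used (2), and the two terms come from $z\neq0$ and $z=0$. It follows that $\|1_\Xi\hat\psi\|_2^2\ll L^2q^{1-8\beta}$, and so $\|1_\Xi\widehat{\mu f}\|_2^2\ll q^{1-4\beta}$. Since $\widehat{\mu f}=q\nu+q\,\nu*b$ and $\|q\nu\|_2^2\ll1/q$, we conclude that
$$\|1_\Xi\,(\nu*b)\|_2\ll q^{-1/2-2\beta}.$$
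Also $\mathbb E_{\zeta\in X}|b(\xi-\zeta)|\ll q^{\beta-1}\omega(\xi)$. By Cauchy–Schwarz and (8), the contribution of $\Xi$ to $T$ has modulus
$$\ll q^{\beta-1}\Big(\sum|b|\,\omega^2\Big)^{1/2}\|b\|_\infty^{1/2}\,\|1_\Xi\,(\nu*b)\|_2\ll q^{-2-\beta}.$$

**Step 4: discarding exceptional terms.** Consider triples $(\zeta,\eta,\xi)$ with $\zeta,\eta\in B$ and $\xi\notin\Xi$. Call such a triple *regular* if $\xi\in\Gamma$ and $\xi-\zeta,\ \xi-\eta\in D$, and *exceptional* otherwise. We claim that
$$\sum_{\text{exceptional}}w(\zeta)w(\eta)\,|b(\xi)b(\xi-\zeta)b(\xi-\eta)|\le\varepsilon+o(1).\tag{12}$$
Each $\xi$ contributes at most $|b(\xi)|\omega(\xi)^2$. Those with $\omega(\xi)\ge M/q$ contribute at most $\varepsilon$, by (9). Those with $\omega(\xi)<M/q$ and $\xi\notin\Gamma$ contribute $O(q^{-1/2}+M^{-1})$, by (8) and (10). The remaining $\xi$ satisfy $|b(\xi)|\omega(\xi)\le M^2w(\xi)$, and one of $\xi-\zeta$, $\xi-\eta$ lies outside $D$. They contribute at most
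$$2M^2\sum_{s\notin D}|b(s)|\,w_2(s)\le\frac{2\|b\|_2^2}{Mq}\ll M^{-1}.$$
This proves (12).

Let $\Delta(\zeta)$ be the sum of $|b(\xi)b(\xi-\zeta)b(\xi-\eta)|$ over exceptional triples with first entry $\zeta$. This function is homogeneous, and by (12) its average on $B$ is $O(\varepsilon q)$. Let $B'$ consist of those $\zeta\in B\cap\Gamma$ at which $\Delta$ is at most four times its average. Then $B'$ is homogeneous and $|B'|\ge|B|/2$.

For $X,Y$ as in the proposition, the exceptional triples contribute $O(\varepsilon q/|Y|)=O(\varepsilon q^{-2})$ to $T$. Fix $\varepsilon$ small enough in terms of $\delta$. By (11) and Step 3, the regular triples then contribute $\gg q^{-2}$ in modulus. By the definition of $D$,
$$q^{-2}\ll\frac{q^{-1}(M^3q)^2}{|X||Y|}\,\langle1_X,R^21_Y\rangle.$$
This gives (7). ∎

## 4. A distinguished direction

**Proposition 5.** *There are a one-dimensional subspace $\ell\subset V$ and a homogeneous set $B_1\subseteq B\setminus\ell$ such that $|B_1|\gg q^3$ and $w(\zeta+\ell)\gtrapprox q^{-1}$ for all $\zeta\in B_1$.*

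*Proof.* **Step 1: some power of $R$ is spread out.** Call $t\in[0,3]$ *attainable* if, along a subsequence, there are a fixed integer $m\ge0$ and sets $\mathcal E\subseteq B'\times B'$ with
$$|\mathcal E|\gtrapprox q^{6-t},\qquad R^m\gtrapprox q^{t-3}\ \text{ on }\mathcal E.$$
The value $t=3$ is attainable with $m=0$. We show that if $t>0$ is attainable, then so is some value at most $t'=\max(t-\beta/2,0)$. After boundedly many repetitions, this shows that $0$ is attainable.

The row and column sums of $R^m$ are $\lessapprox1$. So all degrees in the bipartite graph $\mathcal E$ are $\lessapprox q^{3-t}$. Put $J=\lceil q^{t'}\rceil$. For $\zeta\in B'$, let $N(\zeta)=\{\xi:(\zeta,\xi)\in\mathcal E\}$. Let $Y_\zeta$ consist of the $\lfloor|B'|/(2J)\rfloor$ elements $\eta\in B'$ with the largest values of $R^{m+2}(\zeta,\eta)$.

Choose $\zeta_1,\dots,\zeta_J\in B'$ independently and uniformly at random, and put
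$$X=\bigcup_jN(\zeta_j),\qquad Y=B'\setminus\bigcup_jY_{\zeta_j}.$$
Then $|Y|\ge|B'|/2$. A vertex of degree $d$ lies in $X$ with probability at least $\frac12\min(1,Jd/|B'|)\gtrapprox Jd/|B'|$. Therefore
$$\mathbb E|X|\gtrapprox Jq^{3-t}\ge q^{3-\beta/2}.$$
By (7), every outcome satisfies $\langle1_X,R^21_Y\rangle\ge q^{-o(1)}(|X|-q^{3-\beta})$. On the other hand,
$$\langle1_X,R^21_Y\rangle\lessapprox q^{3-t}\sum_{j=1}^J\ \sum_{\eta\in B'\setminus Y_{\zeta_j}}R^{m+2}(\zeta_j,\eta).$$
Taking expectations gives
$$\sum_{\zeta\in B'}\ \sum_{\eta\in B'\setminus Y_\zeta}R^{m+2}(\zeta,\eta)\gtrapprox q^3.$$
By the choice of $Y_\zeta$, each entry in this sum is $\lessapprox q^{t'-3}$. Entries below $q^{-4}$ contribute $O(q^2)$. Dyadic pigeonholing and passing to a subsequence now give an attainable $t''\le t'$. Here $t''\ge0$ because there are only $O(q^6)$ pairs.

**Step 2: large entries of $R^m$ have few differences.** We claim that for each fixed $m\ge1$ there is $v_m\ge0$ with
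$$R^m(\zeta,\eta)\le v_m(\zeta-\eta)+q^{-7/2+o(1)},\qquad\|v_m\|_2^2\lessapprox q^{-1}.$$
Take $v_1=w_2$. Given $v_m$, we may replace its values below $q^{-7/2}$ by zero, after which $\|v_m\|_1\lessapprox q^{5/2}$. The bound on the row sums of $R$ gives
$$R^{m+1}(\zeta,\eta)\le(v_m*w_2)(\zeta-\eta)+q^{-7/2+o(1)},$$
and (5) completes the induction. Consequently:

$(*)$ *If $R^m\gtrapprox q^{-3}$ on a set of pairs $(\zeta,\eta)$, then these pairs have $\lessapprox q^5$ distinct differences $\zeta-\eta$.*

**Step 3: a popular difference.** We use a third-moment energy argument, in the spirit of [1, 10]. Take $m\ge1$ and $\mathcal E$ witnessing that $0$ is attainable. Let $S$ be the set of differences of pairs in $\mathcal E$. By $(*)$, $|S|\lessapprox q^5$. Delete the differences that occur fewer than $|\mathcal E|/(2|S|)$ times, together with their pairs. We still have $|\mathcal E|\gtrapprox q^6$. Each remaining difference occurs $\gtrapprox q$ times, so $1_S\lessapprox q^3w_2$.

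By Cauchy–Schwarz, there are $\gtrapprox q^9$ triples $(\zeta,\zeta',\eta)$ with $(\zeta,\eta),(\zeta',\eta)\in\mathcal E$. After deleting at most half of them, each pair $(\zeta,\zeta')$ that occurs does so $\gtrapprox q^3$ times. For such a pair, $R^{2m}(\zeta,\zeta')\gtrapprox q^{-3}$. By $(*)$, the differences $\zeta-\zeta'$ lie in a set $S'$ with $|S'|\lessapprox q^5$. By (6), the number of possible values of $(\zeta-\eta,\zeta-\zeta')$ is therefore at most
$$\sum_{s\in S,\ s'\in S'}1_S(s-s')\lessapprox q^3\langle w*1_S,\,w*1_{S'}\rangle\lessapprox q^8.$$
Two triples with the same value are translates of each other. By Cauchy–Schwarz,
$$\sum_h|B'\cap(B'+h)|^3\gtrapprox q^{18}/q^8=q^{10}.$$
The term $h=0$ is $O(q^9)$, and $\sum_h|B'\cap(B'+h)|^2\ll q^8\|w_2\|_2^2\ll q^7$. So some $h\ne0$ has $|B'\cap(B'+h)|\gtrapprox q^3$.

Let $\ell=\mathbb F_qh$ and $\bar w(\zeta)=w(\zeta+\ell)$. As $B'$ is homogeneous, all nonzero multiples of $h$ are equally popular. Hence $\sum_{\zeta\in B'}|B'\cap(\zeta+\ell)|\gtrapprox q^4$. Each term is at most $q$, so there is $X\subseteq B'$ with $|X|\gtrapprox q^3$ and $\bar w\gtrapprox q^{-1}$ on $X$.

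**Step 4: from $X$ to half of $B'$.** Suppose that $X',Y'\subseteq\Gamma$, with $\bar w\ge\sigma/q$ on $X'$ and $\bar w\le\tau/q$ on $Y'$. Since $1_\Gamma\lessapprox q^2w$, the function $1_\ell*1_{Y'}$ has maximum $\lessapprox\tau q$ and sum $\lessapprox q^4$. Using $1_{X'}\le(q/\sigma)\,w*1_\ell$ and (6), we get
$$\langle1_{X'},R1_{Y'}\rangle\le\frac q\sigma\,\langle w_3,\,1_\ell*1_{Y'}\rangle\lessapprox q^3\,\frac{\sqrt\tau}{\sigma}.\tag{13}$$

Now let $\tau/q$ be a median of $\bar w$ on $B'$. We claim that $\tau\gtrapprox1$, and we may assume $\tau\le1$. Let $Y=\{\eta\in B':\bar w(\eta)\le\tau/q\}$. Let $\Gamma_-$ be the part of $\Gamma$ where $\bar w\le\tau^{1/4}/q$, and let $\Gamma_+=\Gamma\setminus\Gamma_-$. By (7), the row-sum bound and (13),
$$q^3\lessapprox\langle1_X,R^21_Y\rangle\lessapprox\langle1_X,R1_{\Gamma_-}\rangle+\langle1_{\Gamma_+},R1_Y\rangle\lessapprox q^3(\tau^{1/8}+\tau^{1/4}).$$
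This proves the claim. Take $B_1=\{\zeta\in B'\setminus\ell:\bar w(\zeta)\ge\tau/q\}$. ∎

## 5. Passing to an affine chart

Choose dual coordinates on the physical and frequency sides so that $V=\mathbb F_q\times U$, where $U=\mathbb F_q^7$ and $\ell=\mathbb F_q\times\{0\}$. The set
$$A_1=\{x\in U:(1,x)\in A\}$$
has no three collinear points and has density $O(1/q)$ in $U$.

**Proposition 6.** *There is a real function $g$ on $U$ with*
$$\mathbb E\,1_{A_1}g^4\gg q^{-1}\tag{14}$$
*such that $u=|\hat g|$ and $H=\operatorname{supp}u$ satisfy*
$$q^{-1}\lessapprox u\ll q^{-1}\ \text{ on }H,\qquad\|u\|_2^2\ll q^{-1},\qquad|H|\lessapprox q,\tag{15}$$
$$\|u*v\|_2\ll\|v\|_2\quad\text{whenever }|\operatorname{supp}v|\le q^5.\tag{16}$$

*Proof.* Regard $\bar w$ as a function on $U$. It is $O(1/q)$ by (1), and its inverse Fourier transform is $x\mapsto F(0,x)$. By (2),
$$\|\bar w*v\|_2^2\ll\|v\|_2^2+q^{-5}\|v\|_1^2.$$
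Thus (16) holds for any nonnegative function $u\ll\bar w$.

Let $G=q^{-2}\check1_{B_1}$, a real homogeneous function on $V$. We have
$$-\mathbb E\,\mu G=-q^{-2}\sum_{B_1}b\gg1,\qquad\mathbb E\,G^2\ll q^{-1}.$$
In particular $\mathbb E\,\mu G^2\ll1$. Also $\mathbb E\,\mu1_{\{0\}\times U}\ll1/q$. By Cauchy–Schwarz, the hyperplane $\{0\}\times U$ contributes $O(q^{-1/2})$ to $\mathbb E\,\mu G$. By homogeneity, $g_0(x)=G(1,x)$ therefore satisfies
$$|\mathbb E\,1_{A_1}g_0|\gg q^{-1},\qquad\mathbb E\,g_0^2\ll q^{-1}.$$

Put $I_\xi=\{t:(t,\xi)\in B_1\}$. For $\lambda\ne0$ we have $\hat g_0(\lambda\xi)=q^{-2}\sum_{t\in I_\xi}e(\lambda t)$. Hence $\hat g_0(0)=0$ and $|\hat g_0|\ll\bar w$. By Parseval on $\mathbb F_q$, every one-dimensional subspace $\Lambda\subset U$ satisfies
$$\sum_\Lambda|\hat g_0|^2\le q^{-2},\qquad\sum_\Lambda|\hat g_0|\le q^{-1/2}.\tag{17}$$

Let $\mathcal Z$ be the set of $\Lambda$ on which $\hat g_0$ is not identically zero. By Proposition 5, $\bar w(\Lambda\setminus\{0\})\gtrapprox1$ for $\Lambda\in\mathcal Z$. So $|\mathcal Z|\lessapprox q$ by (1), and by (3) each proper subspace of $U$ contains $\lessapprox1$ members of $\mathcal Z$. For $d\le3$, it follows that $\lessapprox q^d$ quadruples in $\mathcal Z^4$ span a space of dimension $d$.

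Fix $0<\gamma\le1/4$. Let $g'$ be the part of $g_0$ formed by the Fourier coefficients of modulus less than $q^{-1-\gamma}$. Then
$$\|g'\|_4^4\le\sum_{\xi_1+\dots+\xi_4=0}\ \prod_i|\hat g'(\xi_i)|.$$
Group the terms according to the subspaces $\Lambda_i\in\mathcal Z$ containing $\xi_i$. Their span has dimension $d\le3$. We bound the contribution of one quadruple $(\Lambda_i)$ using (17).

* If $d=3$, the solutions form a one-dimensional space. Either some $\xi_i$ vanishes identically and the contribution is zero, or each $\xi_i$ runs once through $\Lambda_i$. Cauchy–Schwarz on two of the factors gives the bound $q^{-2-2\gamma}q^{-2}$.
* If $d=2$, two suitable variables are determined by the other two. This gives the bound $q^{-2-2\gamma}q^{-1}$.
* If $d=1$, one variable is determined by the other three. This gives the bound $q^{-1}q^{-3/2}$.

Hence $\|g'\|_4^4\lessapprox q^{-1-2\gamma}$, and Hölder's inequality gives $\mathbb E\,1_{A_1}|g'|=o(1/q)$. The last estimate remains true if $\gamma=\gamma(q)\to0$ sufficiently slowly.

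Make such a choice and put $g=g_0-g'$. This function is real and satisfies (15) and (16). Also $\mathbb E\,1_{A_1}|g|\gg1/q$, which gives (14) by Hölder's inequality. ∎

## 6. Rearranging walks

The function $u$ is even. Put $u_2=u*u$ and $u_3=u*u*u$. By (15) and (16),
$$\|u_2\|_2^2\ll q^{-1},\qquad\|u_3\|_2^2\ll q^{-1}.$$
Give a pair $(\xi,\xi')\in H^2$ the *weight* $u(\xi)\,u_2(\xi-\xi')\,u(\xi')$. For $C_1\ge1$ let
$$H(C_1)=\{\xi\in H:u_3(\xi)\le C_1u(\xi)\}.$$
The pairs with an entry outside $H(C_1)$ have total weight at most
$$2\sum_{\xi\in H\setminus H(C_1)}u(\xi)u_3(\xi)\le\frac{2\|u_3\|_2^2}{C_1}\ll\frac1{C_1q}.\tag{18}$$

The next lemma converts our $q^{o(1)}$ estimates into bounds independent of $q$.

**Lemma 7.** *For every $\varepsilon>0$ there is $K=K(\varepsilon,\delta)$ such that, for all large $q$, the pairs $(\xi,\xi')\in H^2$ with $u(\xi)\ge K\,u_2(\xi-\xi')$ have total weight at most $\varepsilon/q$.*

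*Proof.* We choose constants in the following order: $C_1$, a large even integer $m$, a small $\theta>0$, and $K$. Let $\mathcal E$ be the set of pairs in the statement. Suppose that its weight exceeds $\varepsilon/q$ for arbitrarily large $q$. Choose $C_1$ so that (18) is at most $\varepsilon/(4q)$, and delete from $\mathcal E$ the pairs with an entry outside $H(C_1)$.

**Step 1: confining sums to a small set.** Apply the Balog–Szemerédi–Gowers theorem repeatedly, removing a set of small doubling as long as the remainder has large energy. Since $|H|\lessapprox q$, for a sufficiently small $\gamma=\gamma(\theta)>0$ this gives a partition $H=X_0\cup X_1\cup\dots\cup X_J$ with
$$\mathsf E(X_0)\le q^{3-\gamma},\qquad J\le q^\theta,\qquad|X_j|\ge q^{1-\theta},\quad|X_j-X_j|\le q^{1+\theta}\quad(j\ge1).$$
Call $i,j\ge1$ *linked* if $|X_i\cap(X_j+s)|\ge q^{1-5\theta}$ for some $s$.

For $X,X'\subseteq H$, Cauchy–Schwarz bounds the weight of $X\times X'$ by $O(q^{-5/2}\mathsf E(X,X')^{1/2})$. We have $\mathsf E(X_0,H)\lessapprox q^{3-\gamma/2}$, and $\mathsf E(X_i,X_j)\lessapprox q^{3-5\theta}$ when $i,j\geq1$ are not linked. So the pairs that meet $X_0$ or join unlinked classes have total weight $o(1/q)$. Delete them as well. The remaining set $\mathcal E$ has weight at least $\varepsilon/(2q)$.

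If $i,j$ are linked, Ruzsa's triangle inequality with $Z=X_i\cap(X_j+s)$ gives $|X_i-X_j|\le q^{1+7\theta}$. Consider a sequence $j_0,\dots,j_m$ with consecutive terms linked, and put $Y=X_{j_0}\cup\dots\cup X_{j_m}$. Further uses of the triangle inequality give $|Y-Y|\le q^{1+O_m(\theta)}$. The Plünnecke–Ruzsa inequality then gives
$$|(m+1)Y-mY|\le q^{1+O_m(\theta)}.$$
Let $\Omega$ be the union of the sets $(m+1)Y-mY$ over these at most $J^{m+1}$ sequences. Choose $\theta=\theta(m)$ so small that $|\Omega|\le q^2$.

**Step 2: counting walks.** A *walk* is a sequence $(\xi_0,\dots,\xi_m)$ in $U$. Its *steps* are $s_i=\xi_i-\xi_{i-1}$, and its *weight* is
$$u(\xi_0)\,u_2(s_1)\cdots u_2(s_m)\,u(\xi_m).$$
For $v,v'$ supported on $\Omega$, (16) gives $|\langle v,u_2*v'\rangle|=|\langle u*v,u*v'\rangle|\le C_2\|v\|_2\|v'\|_2$, where $C_2$ depends only on $\delta$. Hence
$$\text{the walks contained in }\Omega\text{ have total weight at most }C_2^m\|u\|_2^2.\tag{19}$$

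Call a walk *alternating* if $(\xi_i,\xi_{i-1})$ and $(\xi_i,\xi_{i+1})$ lie in $\mathcal E$ for every odd $i$. Let $P(\xi,\xi')=u_2(\xi-\xi')1_{\mathcal E}(\xi,\xi')$. Then
$$\langle u,Pu\rangle\ge\frac{\varepsilon}{2q}\ge\varepsilon_1\|u\|_2^2$$
for some $\varepsilon_1=\varepsilon_1(\varepsilon,\delta)>0$. Thus $\|Pu\|_2\ge\varepsilon_1\|u\|_2$. By the spectral theorem and Jensen's inequality, the alternating walks have total weight
$$\langle u,(P^{\mathsf T}P)^{m/2}u\rangle\ge\varepsilon_1^m\|u\|_2^2.\tag{20}$$

**Step 3: rigid walks.** Say that a step $s$ is *available at* $\xi$ if $u(\xi+s)\ge Ku_2(s)$. In an alternating walk, $s_i$ is available at $\xi_{i-1}$ for every odd $i$. Call an alternating walk *rigid* if, for every odd $i$, no step $s_j$ with $j>i$ is available at $\xi_{i-1}$.

Fix an odd $i$ and some $j>i$. We bound the weight of the alternating walks in which $s_j$ is available at $\xi_{i-1}$. Fix $\xi_i,\dots,\xi_m$. This determines $s_j$, and $u_2(s_j)>0$ because $s_j\in H-H$.

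All vertices lie in $H(C_1)$. So summing $u(\xi_0)u_2(s_1)\cdots u_2(s_{i-1})$ over $\xi_0,\dots,\xi_{i-2}$ gives at most $C_1^{i-1}u(\xi_{i-1})$. Next, $u_2(s_i)\le u(\xi_i)/K$, and
$$\sum_{\xi:\ s_j\text{ available at }\xi}u(\xi)\le\sum_\xi\frac{u(\xi)\,u(\xi+s_j)}{K\,u_2(s_j)}=\frac1K.$$
Thus the sum of $u(\xi_0)u_2(s_1)\cdots u_2(s_i)$ over $\xi_0,\dots,\xi_{i-1}$ is at most $C_1^{i-1}K^{-2}u(\xi_i)$. Summing over the remaining vertices gives total weight at most $C_1^mK^{-2}\|u\|_2^2$.

Choose $K$ so that $m^2C_1^mK^{-2}\le\varepsilon_1^m/2$. By (20), the rigid walks have total weight at least $\frac12\varepsilon_1^m\|u\|_2^2$.

**Step 4: permuting the steps.** Take a rigid walk, keep $\xi_0$ fixed, and apply one of the $m!$ permutations to its steps. The new walk has the same endpoints and the same weight. Its vertices have the form $\xi_0+\sum_{i\in I}(\xi_i-\xi_{i-1})$, so they lie in $\Omega$.

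A given walk arises from at most $m^{m/2}$ pairs consisting of a rigid walk and a permutation. To see this, label its steps and reconstruct the rigid order from the start. At an odd position, the next step must be the only unused labelled step that is available at the current vertex. At an even position there are at most $m$ choices.

By (19), it follows that
$$\tfrac12\,m!\,\varepsilon_1^m\le m^{m/2}C_2^m.$$
This is false when $m$ is large in terms of $\varepsilon_1$ and $C_2$. Neither constant depends on $m$, $\theta$ or $K$, so we may choose $m$ this large at the outset. ∎

## 7. Proof of Theorem 1

### A large subset with bounded doubling

Let $\varepsilon>0$ be small. Take $K$ from Lemma 7, and take $C_1$ so that (18) is at most $\varepsilon/q$. For $\xi\in H(C_1)$ put
$$N_\xi=\{\xi'\in H:K\,u_2(\xi-\xi')>\max(u(\xi),u(\xi'))\},\qquad g_\xi(x)=\sum_{\xi'\in N_\xi}\hat g(\xi')\,e(\xi'\cdot x).$$
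The two inequalities defining $N_\xi$ give
$$\|\hat g_\xi\|_1\le\frac{K\,u_3(\xi)}{u(\xi)}\le KC_1,\qquad\|g_\xi\|_2^2\le K\,u_3(\xi)\le KC_1\,u(\xi).\tag{21}$$

Call $(\xi,\xi')\in H^2$ *bad* unless $\xi\in H(C_1)$ and $\xi'\in N_\xi$. By Lemma 7 and (18), the bad pairs have total weight at most $3\varepsilon/q$. Let $\rho(s)$ be the sum of $u(\xi)u(\xi')$ over bad pairs with $\xi-\xi'=s$. Since $0\le\rho\le u_2$,
$$\|\rho\|_2^2\le\langle\rho,u_2\rangle\le3\varepsilon/q.$$
Define
$$\Phi(x)=\sum_{\xi\in H(C_1)}\hat g(\xi)\,e(\xi\cdot x)\,\overline{g_\xi(x)}^{\,3}.$$
Expand $g^4=g\bar g^3$ as a sum over quadruples $(\xi,\xi_1,\xi_2,\xi_3)\in H^4$. The terms missing from $\Phi$ are those in which some $(\xi,\xi_i)$ is bad. Hence the Fourier coefficients of $g^4-\Phi$ are bounded in modulus by $3\rho*u*u$. Two applications of (16) give $\|g^4-\Phi\|_2^2\ll\varepsilon/q$, and therefore
$$\mathbb E\,1_{A_1}|g^4-\Phi|\ll\sqrt\varepsilon/q.$$

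Fix $\varepsilon$ small enough in terms of $\delta$. Then $K$ and $C_1$ depend only on $\delta$, and (14) and (15) give
$$\sum_{\xi\in H(C_1)}u(\xi)\,\mathbb E\,1_{A_1}|g_\xi|^3\gg q^{-1}\gg\sum_\xi u(\xi)^2.$$
So there is $\xi\in H(C_1)$ with $\mathbb E\,1_{A_1}|g_\xi|^3\gg u(\xi)$. Write $\phi=g_\xi$ and $p=u(\xi)\gtrapprox q^{-1}$. Together with (21), we have
$$\|\phi\|_\infty\le\|\hat\phi\|_1\ll1,\qquad\|\phi\|_2^2\ll p,\qquad\mathbb E\,1_{A_1}|\phi|^3\gg p.$$

Let $A_2=\{x\in A_1:|\phi(x)|\ge c\}$, where $c>0$ is a small constant. Points with $|\phi|<c$ contribute $O(cp)$ to the last expectation, so $A_2$ has density $\gg p$. By Chebyshev's inequality, its density is also $O(p)$.

Put $v=\widehat{|\phi|^2}$. Then $\|v\|_1\ll1$ and $\|v\|_2^2\ll p$, so $\|v\|_{4/3}\le\|v\|_1^{1/2}\|v\|_2^{1/2}\ll p^{1/4}$. By Parseval and Hölder,
$$p\ll\mathbb E\,1_{A_2}|\phi|^2\le\|\widehat{1_{A_2}}\|_4\,\|v\|_{4/3}\ll p^{1/4}\,\|\widehat{1_{A_2}}\|_4.$$
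Thus $\mathsf E(A_2)=|U|^3\|\widehat{1_{A_2}}\|_4^4\gg|A_2|^3$. The Balog–Szemerédi–Gowers theorem gives a set $A_3\subseteq A_2\subseteq A_1$ with
$$|A_3|\gtrapprox q^6,\qquad|A_3-A_3|\ll|A_3|.$$

### Three collinear points

**Odd $q$.** Form a tripartite graph on disjoint copies of $A_3$, $A_3+A_3$ and $A_3+A_3+A_3$. By the Plünnecke–Ruzsa inequality it has $O(|A_3|)$ vertices. For all $x,a\in A_3$, insert the triangle $(x,\ x+a,\ x+2a)$. These $|A_3|^2$ triangles are edge-disjoint.

By the Ruzsa–Szemerédi theorem there is a further triangle. It yields $a+a'=2a''$ with $a,a',a''\in A_3$ not all equal. These three points are distinct and collinear.

**Even $q$.** By the Freiman–Ruzsa theorem, $A_3$ has density $\gg1$ in a coset of an additive subgroup $Q\le U$. Choose $\lambda\in\mathbb F_q\setminus\{0,1\}$ and put $Q'=Q\cap\lambda^{-1}Q$. Then $|Q'|\ge|Q|^2/q^7\to\infty$. By averaging over the coset, there is $x$ such that
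$$\Pi=\{(y,z)\in Q'\times Q':x+y+\lambda z\in A_3\}$$
has size $\gg|Q'|^2$.

We now use Solymosi's argument for corners [12]. On three copies of $Q'$, the triangles $(y,z,y+z)$ with $(y,z)\in\Pi$ are edge-disjoint. So their union contains a further triangle $(y,z,t)$, and $d=t-y-z$ is nonzero. Its three edges show that $(y,z)$, $(y+d,z)$ and $(y,z+d)$ all lie in $\Pi$. With $x'=x+y+\lambda z$, the set $A_3$ therefore contains the distinct collinear points $x'$, $x'+d$ and $x'+\lambda d$.

In both cases $A_1$ contains three collinear points, which contradicts the fact that $\mathcal K$ is a cap. This proves Theorem 1. ∎
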